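\documentclass[11pt]{article}
\usepackage[left=2.7cm,right=2.7cm,top=2.2cm,bottom=2.2cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\newtheorem{assumption}[definition]{Assumption}
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\tP}{\widetilde{\mathbb{P}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\beeta}{\boldsymbol{\eta}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\tN}{\widetilde{N}}
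\newcommand{\tS}{\widetilde{S}}
\newcommand{\1}{\mathbf{1}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{Mixing Rates and Exponentially Stable Filtering for Jump-Diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A nonlinear filter is known to forget its initial condition whenever the signal is ergodic in total variation and is observed in independent nondegenerate noise. That theorem gives no rate, and it does not cover correlated noise. We address both gaps. For an arbitrary hidden Markov model with a mixing signal, we give a necessary and sufficient criterion for forgetting. We then prove that a filter which forgets at all inherits exponential mixing, or polynomial mixing with the same exponent, from the signal. In particular, geometric ergodicity alone makes the filter exponentially stable under any independent nondegenerate observation noise. By freezing the driving noise as a c\`adl\`ag rough path, we reach the same conclusion for correlated jump-diffusions whose unobserved Brownian noise is bracket generating.
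\end{abstract}

\noindent
Keywords: filter stability, geometric ergodicity, correlated noise, c\`adl\`ag rough paths.

\noindent
MSC 2020 classification: 60G35, 60J05, 60L20, 93E11.

\tableofcontents

\section{Introduction}

A stochastic filter tracks the conditional law $\pi^\mu_n$ of a hidden Markov signal $X_n$, given the observations up to time $n$ and an initial law $\mu$. In practice $\mu$ is rarely known, and the filter is run for a long time. One therefore needs the filter to be \emph{stable}, meaning that two filters with different initial laws approach each other, and one needs to know how fast this happens. The natural expectation is that the filter inherits the mixing of the signal. For a geometrically ergodic signal, this would mean that
\begin{equation}\label{eq: intro rate}
\limsup_{n \to \infty} \frac{1}{n} \log \|\pi^\mu_n - \pi^\nu_n\| < 0
\end{equation}
almost surely, where the distance is that of total variation.

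We study this question for general hidden Markov models, and for correlated jump-diffusions
\begin{equation}\label{eq: model}
\begin{split}
\d X_t &= b(X_t) \dd t + \sigma_0(X_t) \dd B_t + \sigma_1(X_t) \dd Y_t + \sum_{i=1}^2 \int_{\U_i} f_i(X_{t-}) g_i(u) \, \tN_i(\d t,\d u),\\
\d Y_t &= h(X_t) \dd t + \d W_t.
\end{split}
\end{equation}
Here $B$ and $W$ are independent Brownian motions, and $\tN_i = N_i - \nu_i(\d u) \dd t$. The measure $N_1$ is Poisson, while $N_2$ has a signal-dependent compensator $\lambda(X_{t-},u) \, \nu_2(\d u) \dd t$. One observes $Y$ and $N_2$, and both of these also drive the signal.

The ergodic theory of filters goes back to Blackwell \cite{Blackwell} and Kunita \cite{Kunita}. Kaijser \cite{Kaijser} showed that ergodicity of the signal is not enough when the observations are degenerate, and a gap in Kunita's argument was identified in \cite{BCL}. The qualitative problem was settled by van Handel \cite{vH}: the filter is stable if the signal is ergodic in total variation and the observations have a positive density given the signal. Tong and van Handel \cite{TvH1,TvH2} extended this to bivariate chains and to infinite dimensions. These results rest on zero-two laws and martingale convergence, and yield no rate.

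Rates have so far required more than mixing of the signal. Atar and Zeitouni \cite{AZ} and Del Moral and Guionnet \cite{DMG} derive \eqref{eq: intro rate} from two-sided bounds on a transition density, and the lower bound is relaxed in \cite{CL}. The results closest to ours are those of Kleptsyna and Veretennikov \cite{KV} and of Douc, Fort, Moulines and Priouret \cite{DFMP}, who localise the two-sided bounds and add recurrence or drift conditions. Lember and Sova \cite{LS} use related bounds for bivariate chains. McDonald and Y\"uksel \cite{MY} avoid upper bounds, at the price of an inequality linking the Dobrushin coefficients of the signal and the observation. The recent duality theory of Mehta \cite{Mehta} relates stability to a Poincar\'e-type constant. As far as we know, it has remained open whether \eqref{eq: intro rate} holds in van Handel's setting when the signal is geometrically ergodic, or even when it satisfies Doeblin's condition.

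Correlated noise poses a second difficulty. When $\sigma_1 \neq 0$, the path of the signal can reveal part of the observation exactly, so the nondegeneracy assumption of \cite{vH,TvH1,TvH2} is no longer available. On a finite horizon such models can be handled by freezing the noise as a rough path, proving estimates for the frozen equation, and then making the path random again. This idea was introduced in \cite{CDFO}, and was developed for jump-diffusions by Allan, Pieper and Teichmann \cite{APT}, who used it to show that the filter is a continuous function of the lifted observation noise. Our study of the long-time behaviour of the filter has two steps, the second of which also freezes the noise as a rough path.

The first step is to freeze the observations and take two independent copies of the signal. We slice time into blocks, and try to exchange the futures of the two copies across each block. The blocks on which an exchange is possible can be recognised from each copy separately. Once the observations are made random again, each copy has the law of the original signal, so these blocks can be counted using the mixing of the signal alone. Exchanging independent copies is the idea behind disagreement percolation \cite{vdB}, and two copies were used by Giacomin and Toninelli \cite{GT} to prove decay of correlations in disordered polymers. That a sample from the posterior has the law of the true signal is the Nishimori identity \cite{Nishimori}. Our notion of a \emph{cut} is a conditional form of Nummelin's splitting \cite{Nummelin}.

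The second step is to find cuts for \eqref{eq: model}, and this is where rough paths are used. We insert a very fast control into the unobserved Brownian motion. On the short interval concerned the frozen rough path is small, so continuity of the solution map allows us to steer the signal anywhere, whatever was observed. This is a conditional version of the finite-dimensional perturbation argument for positivity of densities; cf.~\cite{AKS}.

Together, these steps give a necessary and sufficient criterion for forgetting (Theorem~\ref{thm: criterion}), and show that forgetting always occurs at an exponential or polynomial rate if the signal mixes at such a rate (Theorem~\ref{thm: rates}). We deduce \eqref{eq: intro rate} for every geometrically ergodic signal observed in independent nondegenerate noise, with no bounds or moment conditions on the observation density (Theorem~\ref{thm: independent}). We also deduce it for \eqref{eq: model} when the columns of $\sigma_0$ are bracket generating (Theorem~\ref{thm: correlated}). The proofs do not use the qualitative results of \cite{vH,TvH1,TvH2}.

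Section~\ref{sec: prelim} fixes the setting and recalls what we need about rough paths. The switching inequality is proved in Section~\ref{sec: switching}, and is turned into rates in Section~\ref{sec: rates}. The two classes of models are treated in Section~\ref{sec: filtering}, and two auxiliary proofs are given in the appendix.

\section{Preliminaries}\label{sec: prelim}

\subsection{Basic notation}

All state spaces are standard Borel. Conditional laws and densities may therefore be chosen jointly measurable in their parameters, and we always do so. We write $\cL(U \,|\, W)$ for the conditional law of $U$ given $W$, and $\|\mu - \nu\| = \sup_A |\mu(A) - \nu(A)|$ for probability measures $\mu, \nu$. For a sequence $Y$ we set $Y_{(m,n]} = (Y_{m+1}, \ldots, Y_n)$, and use other intervals of indices similarly.

We use two standard facts. First, Jensen's inequality holds for the norm $\|\cdot\|$ and conditional expectations of random measures. Second,
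\begin{equation}\label{eq: symmetry}
\E \big\| \cL(U \,|\, U',W) - \cL(U \,|\, W) \big\| = \E \big\| \cL(U,U' \,|\, W) - \cL(U \,|\, W) \otimes \cL(U' \,|\, W) \big\|.
\end{equation}
In particular, the left-hand side is symmetric in $U$ and $U'$.

\subsection{Hidden Markov models with correlated noise}

Let $P(x,\d x',\d y)$ be a probability kernel from $E$ to $E \times F$. Under $\P^\mu$, the variable $X_0$ has law $\mu$, and $(X_{n+1},Y_{n+1})$ has conditional law $P(X_n,\cdot)$ given the past. We impose no structure on $P$. Any bivariate Markov chain fits this framework, by including the observed component in the signal.

The signal $X$ is a Markov chain, and we denote its kernel by $Q$. We assume that $Q$ has an invariant law $\mu_*$, and write $\P = \P^{\mu_*}$. The \emph{filter} $\pi^\mu_n$ is the conditional law of $X_n$ given $Y_{(0,n]}$ under $\P^\mu$. The memories of the signal and of the filter are measured by
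\begin{equation*}
\beta_0(n) := \int_E \|Q^n(x,\cdot) - \mu_*\| \, \mu_*(\d x), \qquad \beta(n) := \E \big\| \cL(X_n \,|\, X_0, Y_{(0,n]}) - \cL(X_n \,|\, Y_{(0,n]}) \big\|.
\end{equation*}
Thus $\beta(n)$ is the mean distance between the filter which is told $X_0$ and the filter which is not. We say that the filter \emph{forgets} if $\beta(n) \to 0$.

Let $U$ be a function of the chain up to time $s$, and let $U'$ be a function of $X_{s+n}$ and the subsequent steps, both with values in $[0,1]$. The Markov property gives
\begin{equation}\label{eq: covariance}
\big| \E[U U'] - \E[U] \E[U'] \big| \leq \beta_0(n).
\end{equation}

\begin{assumption}[Geometric ergodicity]\label{ass: geometric}
There are a measurable function $V \colon E \to [1,\infty)$ and constants $R \geq 1$ and $r \in (0,1)$ such that, for all $x \in E$ and $n \geq 0$,
\begin{equation*}
Q^n V(x) \leq R \big(1 + r^n V(x)\big), \qquad \|Q^n(x,\cdot) - \mu_*\| \leq R r^n V(x).
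\end{equation*}
\end{assumption}

This follows from the usual drift and minorisation conditions; see \cite[Chs.~15--16]{MT}. By truncating $V$, we see that it implies $\mu_*(V) \leq R$, and hence $\beta_0(n) \leq R^2 r^n$.

The next lemma shows that $\beta$ controls the filter for every initial law. We let $\Pi_k(y)$ be a fixed version of $\cL(X_k \,|\, Y_{(0,k]} = y)$ under $\P$.

\begin{lemma}\label{lem: window}
For every initial law $\mu$ and all $1 \leq k \leq n$,
\begin{equation*}
\E^\mu \big\| \pi^\mu_n - \Pi_k(Y_{(n-k,n]}) \big\| \leq \beta(k) + \|\mu Q^{n-k} - \mu_*\|.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\kappa(x,y)$ be the conditional law of $X_k$ given $Y_{(0,k]} = y$ under $\P^x := \P^{\delta_x}$. By the Markov property, $\pi^\mu_n = \E^\mu[\kappa(X_{n-k},Y_{(n-k,n]}) \,|\, Y_{(0,n]}]$. By Jensen's inequality, the left-hand side is thus at most $\mu Q^{n-k}(\psi)$, where $\psi(x) = \E^x \|\kappa(x,Y_{(0,k]}) - \Pi_k(Y_{(0,k]})\|$. It remains to note that $0 \leq \psi \leq 1$ and $\mu_*(\psi) = \beta(k)$.
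\end{proof}

\subsection{C\`adl\`ag rough paths}

Fix $p \in (2,3)$. A \emph{c\`adl\`ag rough path} $\beeta = (\eta,\eta^{(2)})$ consists of a c\`adl\`ag path of finite $p$-variation and a c\`adl\`ag second level of finite $\frac{p}{2}$-variation, linked by Chen's relation. We write $\|\beeta\|_{p,[s,t]}$ for the sum of these two variation norms on $[s,t]$. The \emph{It\^o lift} of a c\`adl\`ag semimartingale $G$ has second level $\int_s^t (G_{u-} - G_s) \otimes \d G_u$, and is almost surely a c\`adl\`ag rough path. The following facts are taken from \cite{FZ} and \cite{CF}; see also \cite[Sections~2 and 3]{APT}.

\begin{theorem}\label{thm: RDE}
Let $\sV \in C^3_b$.
\begin{itemize}
\item[(i)] The rough differential equation (RDE) $\d \xi = \sV(\xi_-) \dd \beeta$ on $[s,t]$ has a unique solution for each initial value. If $\xi, \tilde{\xi}$ are solutions driven by $\beeta, \tilde{\beeta}$, both of norm at most $K$, then
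\[ \sup_{u \in [s,t]} |\xi_u - \tilde{\xi}_u| \leq C \big( |\xi_s - \tilde{\xi}_s| + \|\beeta - \tilde{\beeta}\|_{p,[s,t]} \big), \]
where $C$ depends only on $p$, $\sV$ and $K$. For the canonical lift of a Lipschitz path, the RDE is the corresponding ODE.
\item[(ii)] If $\beeta$ is the It\^o lift of $G$, and $\xi_s$ is measurable at time $s$, then $\xi$ is almost surely the solution of the It\^o equation $\d \xi = \sV(\xi_-) \dd G$.
\item[(iii)] If $\beeta$ does not jump at $t$, then $\|\beeta\|_{p,[t-\epsilon,t]} \to 0$ as $\epsilon \to 0$.
\end{itemize}
\end{theorem}

For a Lipschitz path $H$, the \emph{translate} $T_H \beeta$ has first level $\eta + H$ and second level
\begin{equation*}
\eta^{(2)}_{s,t} + \int_s^t (\eta_u - \eta_s) \otimes \d H_u + \int_s^t (H_u - H_s) \otimes \d (\eta + H)_u,
\end{equation*}
where the integral against $\eta$ is defined by parts. Thus $T_H 0$ is the canonical lift of $H$, and if $\bG$ is the It\^o lift of $G$, then $T_H \bG$ is the It\^o lift of $G + H$. The following standard estimate is proved in Appendix~\ref{app: translation}.

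\begin{lemma}\label{lem: translation}
Suppose that the norms of $\beeta, \tilde{\beeta}$ and the total variations of $H, \tilde{H}$ on an interval are at most $K$. Then, on that interval, $\|T_H \beeta - T_{\tilde{H}} \tilde{\beeta}\|_p \leq C (\|\beeta - \tilde{\beeta}\|_p + \|H - \tilde{H}\|_{1\textup{-var}})$, where $C$ depends only on $p$ and $K$.
\end{lemma}

\section{A switching inequality for the conditioned signal}\label{sec: switching}

\subsection{Definitions and a preliminary result}

\begin{definition}
A \emph{cut of length $L$} is a measurable function $\rho \colon E \times F^L \times E \to [0,\infty)$ such that $\rho(X_0,Y_{(0,L]},X_L) \cdot \P$ is a finite measure, under which $X_0$ and $X_L$ are conditionally independent given $Y_{(0,L]}$. We also write $\rho$ for the random variable $\rho(X_0,Y_{(0,L]},X_L)$, and call $\P(\rho > 0)$ the \emph{coverage} of the cut.
\end{definition}

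Whether there is a cut of positive coverage depends only on the null sets of the model, which makes cuts easy to find. If the filter is already known to forget, we can find much better ones.

\begin{lemma}\label{lem: bounded cut}
For every $L \geq 1$ there is a cut $\rho$ of length $2L$ such that $0 \leq \rho \leq 1$ and $\E[1 - \rho] \leq 8 \beta(L)$.
\end{lemma}

\begin{proof}
In this proof we write $Y = Y_{(0,2L]}$. Let $m_0, m_1, m_2$ be the conditional laws of $X_0, X_L, X_{2L}$ given $Y$, and let
\[ d_1 = \|\cL(X_0,X_L \,|\, Y) - m_0 \otimes m_1\|, \qquad d_2 = \|\cL(X_L,X_{2L} \,|\, Y) - m_1 \otimes m_2\|. \]
By the Markov property, $\cL(X_0 \,|\, X_L,Y) = \cL(X_0 \,|\, X_L,Y_{(0,L]})$. By \eqref{eq: symmetry}, the mean distance of this measure from $\cL(X_0 \,|\, Y_{(0,L]})$ is $\beta(L)$. Conditioning on $Y$, Jensen's inequality shows that the mean distance of $m_0$ from $\cL(X_0 \,|\, Y_{(0,L]})$ is at most $\beta(L)$. Hence $\E[d_1] \leq 2 \beta(L)$. The same argument, starting from $\cL(X_{2L} \,|\, X_L,Y) = \cL(X_{2L} \,|\, X_L,Y_{(L,2L]})$, gives $\E[d_2] \leq 2 \beta(L)$.

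We now freeze $Y$. Let $r_1(x,z) \in [0,1]$ be the density, with respect to $m_0 \otimes m_1$, of the minimum of this measure and $\cL(X_0,X_L \,|\, Y)$. Define $r_2(z,x')$ in the same way for $(X_L,X_{2L})$, and set
\[ a_1(x) = \int \big(1 - r_1(x,z)\big) \, m_1(\d z), \qquad a_2(x') = \int \big(1 - r_2(z,x')\big) \, m_1(\d z). \]
Then $m_0(a_1) = d_1$ and $m_2(a_2) = d_2$. Since $X_0$ and $X_{2L}$ are independent given $(X_L,Y)$, we have
\begin{align*}
\cL(X_0,X_{2L} \,|\, Y)(\d x,\d x') &\geq \bigg( \int r_1(x,z) r_2(z,x') \, m_1(\d z) \bigg) m_0(\d x) m_2(\d x')\\
&\geq \big(1 - a_1(x) - a_2(x')\big)^+ m_0(\d x) m_2(\d x')\\
&\geq \big(1 - 2a_1(x)\big)^+ m_0(\d x) \, \big(1 - 2a_2(x')\big)^+ m_2(\d x').
\end{align*}
The last step uses that $4 a_1 a_2 \leq a_1 + a_2$ when $a_1, a_2 \in [0,\frac{1}{2}]$. The final measure is a product measure of mass at least $1 - 2d_1 - 2d_2$. We take $\rho$ to be its density with respect to the left-hand side.
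\end{proof}

\subsection{The switching inequality}

Fix a horizon $n$, and write $Y = Y_{(0,n]}$. We enlarge the probability space by a \emph{replica} $X'$. That is, given $Y$, the paths $X_{[0,n]}$ and $X'_{[0,n]}$ are independent and identically distributed. In particular, $(X',Y)$ has the same law as $(X,Y)$.

Let $\rho$ be a cut of length $L$, and let $(s_j,t_j]$, $j = 1, \ldots, k$, be disjoint blocks of length $L$ in $(0,n]$, listed in increasing order. With $Y^j = Y_{(s_j,t_j]}$, we define
\begin{align*}
\rho_j &= \rho(X_{s_j},Y^j,X_{t_j}), & \rho'_j &= \rho(X'_{s_j},Y^j,X'_{t_j}),\\
S_j &= \rho_j \rho'_j, & \tS_j &= \rho(X_{s_j},Y^j,X'_{t_j}) \, \rho(X'_{s_j},Y^j,X_{t_j}).
\end{align*}
The exchange of futures across the $j$-th block will be accepted with the Metropolis-type probability $\alpha_j = S_j / (S_j \vee \tS_j)$, where $0/0 = 0$.

\begin{proposition}\label{prop: switching}
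Let $\iota_j$ be the map which exchanges the last two entries of
\[ \big(Y, X_{[0,s_j]}, X'_{[0,s_j]}, X_{[t_j,n]}, X'_{[t_j,n]}\big). \]
Then, for every nonnegative measurable function $\Phi$ of this vector,
\begin{equation}\label{eq: invariance}
\E[S_j \Phi] = \E[S_j \, \Phi \circ \iota_j].
\end{equation}
Moreover,
\begin{equation}\label{eq: switching}
\beta(n) \leq \E \bigg[ \prod_{j=1}^k (1 - \alpha_j) \bigg].
\end{equation}
\end{proposition}

\begin{proof}
By the Markov property, stationarity and the definition of a cut, the pairs $(X_{[0,s_j]},Y_{(0,s_j]})$ and $(X_{[t_j,n]},Y_{(t_j,n]})$ are conditionally independent given $Y^j$ under $\rho_j \cdot \P$. This independence survives conditioning on a component of each pair. Hence $X_{[0,s_j]}$ and $X_{[t_j,n]}$ are conditionally independent given $Y$ under $\rho_j \cdot \P$. In other words, for almost every $y$, their joint distribution under $\rho_j \cdot \P(\,\cdot\,|\, Y = y)$ is a product $m^-_y \otimes m^+_y$ of finite measures. Under $S_j \cdot \P(\,\cdot\,|\, Y = y)$, the four paths therefore have distribution $m^-_y \otimes m^-_y \otimes m^+_y \otimes m^+_y$, which proves \eqref{eq: invariance}.

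Let $A_j = \prod_{i<j} (1 - \alpha_i)$, and let $f$ be a measurable function with values in $[0,1]$. The map $\iota_j$ exchanges $S_j$ and $\tS_j$, and leaves $A_j$, $X_0$ and $Y$ unchanged. We apply \eqref{eq: invariance} to $\Phi = A_j f(X_0,Y,X_n) / (S_j \vee \tS_j)$, taken to be zero where the denominator vanishes. This gives
\[ \E\big[A_j \alpha_j f(X_0,Y,X_n)\big] = \E\big[A_j \alpha_j f(X_0,Y,X'_n)\big]. \]
Since $\sum_j A_j \alpha_j = 1 - \prod_j (1 - \alpha_j)$, summing over $j$ yields
\[ \big| \E[f(X_0,Y,X_n)] - \E[f(X_0,Y,X'_n)] \big| \leq \E \bigg[ \prod_{j=1}^k (1 - \alpha_j) \bigg]. \]
Given $Y$, the pair $(X_0,X'_n)$ has law $\cL(X_0 \,|\, Y) \otimes \cL(X_n \,|\, Y)$. By \eqref{eq: symmetry}, the supremum of the left-hand side over $f$ is thus $\beta(n)$.
\end{proof}

If $\rho \leq 1$, then $\alpha_j \geq \rho_j \rho'_j$. Writing $\phi_j = 1 - \rho_j$ and $\phi'_j = 1 - \rho'_j$, we then obtain
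\begin{equation}\label{eq: bounded switching}
\beta(n) \leq \E \bigg[ \prod_{j=1}^k \big(1 \wedge (\phi_j + \phi'_j)\big) \bigg].
\end{equation}
Each of $\phi_j$ and $\phi'_j$ involves only one copy of the signal. This will allow us to estimate \eqref{eq: bounded switching} with no knowledge of the joint law of the two copies.

\section{Inheritance of mixing rates}\label{sec: rates}

\subsection{A criterion for forgetting}

\begin{theorem}\label{thm: criterion}
Suppose that $\beta_0(n) \to 0$. The following are equivalent.
\begin{itemize}
\item[(i)] The filter forgets.
\item[(ii)] There is an $L \geq 1$ with $\beta(L) < \frac{1}{16}$.
\item[(iii)] There is a cut with coverage greater than $\frac{1}{2}$.
\end{itemize}
\end{theorem}

\begin{proof}
Clearly (i) implies (ii). By Lemma~\ref{lem: bounded cut}, (ii) implies (iii), since $\P(\rho > 0) \geq \E[\rho]$ when $\rho \leq 1$.

Let $\rho$ be a cut of length $L$ as in (iii), and choose $K \geq 1$ and $\delta > 0$ with $\P(\rho \geq 1/K) \geq \frac{1}{2} + \delta$. We use the $k = \lfloor n/L \rfloor$ consecutive blocks of length $L$. By \eqref{eq: covariance} and Chebyshev's inequality, the proportion of indices with $\rho_j \geq 1/K$ exceeds $\frac{1}{2} + \frac{\delta}{2}$ with probability tending to one. The same is true of $\rho'_j$. Hence, with probability tending to one, at least $\delta k$ indices satisfy $S_j \geq K^{-2}$.

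For $D \geq 1$, call $j$ \emph{exceptional} if $S_j \geq K^{-2}$ and $\tS_j > D$. Let $M_j = \E[\rho_j \,|\, Y]$ and $K' > 0$. By Markov's inequality and \eqref{eq: invariance},
\begin{align*}
\P(j \text{ is exceptional}) &\leq \P(M_j > K') + K^2 \E\big[S_j \1_{\{\tS_j > D, \, M_j \leq K'\}}\big]\\
&= \P(M_j > K') + K^2 \E\big[S_j \1_{\{S_j > D, \, M_j \leq K'\}}\big]\\
&\leq \E[\rho]/K' + 2 K^2 K' \, \E\big[\rho \1_{\{\rho > \sqrt{D}\}}\big].
\end{align*}
In the last line we used that $S_j > D$ forces one of $\rho_j, \rho'_j$ to exceed $\sqrt{D}$, and that these two variables are independent given $Y$. Given $\epsilon > 0$, we may choose $K'$ and then $D$ to make this bound smaller than $\epsilon$, for all $j$ and $n$. The probability of having more than $\delta k/2$ exceptional indices is then at most $2\epsilon/\delta$.

If $S_j \geq K^{-2}$ and $j$ is not exceptional, then $\alpha_j \geq (K^2 D)^{-1}$. By \eqref{eq: switching},
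\[ \beta(n) \leq o(1) + \frac{2\epsilon}{\delta} + \Big(1 - \frac{1}{K^2 D}\Big)^{\delta k/2}. \]
Letting $n \to \infty$ and then $\epsilon \to 0$, we obtain (i).
\end{proof}

\subsection{Polynomial and exponential rates}

\begin{theorem}\label{thm: rates}
Suppose that the filter forgets.
\begin{itemize}
\item[(i)] If $\beta_0(n) = O(n^{-q})$ for some $q > 0$, then $\beta(n) = O(n^{-q})$.
\item[(ii)] If Assumption~\ref{ass: geometric} holds, then $\beta$ decays exponentially. More precisely, if $L$ and $\ell$ are positive integers with $\beta(L) \leq (512 R^2)^{-1}$ and $r^\ell \leq (192 R^3)^{-1}$, then
\begin{equation*}
\beta(n) \leq R \, 2^{-\lfloor n/(2L + 2\ell) \rfloor} \qquad \text{for all } n \geq 1.
\end{equation*}
\end{itemize}
\end{theorem}

\begin{proof}
In both parts we use the cut of length $2L$ from Lemma~\ref{lem: bounded cut}, so that $\E[\phi_j] \leq 8 \beta(L)$.

\emph{(i):}
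Let $n \geq 8L$, and take the three blocks $(0,2L]$, $(3L,5L]$ and $(6L,8L]$. The product $\prod_{j=1}^3 (\phi_j + \phi'_j)$ expands into eight terms. In each term, at least two factors belong to the same copy of the signal, and we bound the remaining factor by $1$. By \eqref{eq: bounded switching} and \eqref{eq: covariance},
\begin{equation*}
\beta(n) \leq 8 \max_{i \neq j} \E[\phi_i \phi_j] \leq 512 \beta(L)^2 + 8 \beta_0(L).
\end{equation*}
Here we also used that $\beta_0$ is non-increasing. Let $u(n) = n^q \beta(n)$, and take $L = \lfloor n/8 \rfloor$, so that $L \geq n/16$ for $n \geq 8$. Then $u(n) \leq 512 \cdot 16^q \beta(L) u(L) + C$. Since $\beta(L) \to 0$, we have $u(n) \leq \frac{1}{2} u(\lfloor n/8 \rfloor) + C$ for all large $n$. Hence $u$ is bounded.

\emph{(ii):}
Let $m = 2L + 2\ell$ and $k = \lfloor n/m \rfloor$. In the middle of each period $((j-1)m,jm]$ we place a block of length $2L$, leaving a gap of length $\ell$ on either side. Let $\theta = 1/(8R)$, and set
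\[ \Gamma_j = \theta + \phi_j/\theta, \qquad \Gamma'_j = \theta + \phi'_j/\theta. \]
Then $(1 \wedge (\phi_j + \phi'_j))^2 \leq \phi_j + \phi'_j \leq \Gamma_j \Gamma'_j$. By \eqref{eq: bounded switching} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq: one copy}
\beta(n) \leq \E \bigg[ \prod_{j=1}^k \Gamma_j^{1/2} (\Gamma'_j)^{1/2} \bigg] \leq \E \bigg[ \prod_{j=1}^k \Gamma_j \bigg].
\end{equation}
The right-hand side concerns only the original chain.

We have $\Gamma_1 \leq 2/\theta$ and $\E[\Gamma_1] \leq \theta + 8\beta(L)/\theta \leq 2\theta$. Using the gap before the block, we obtain $\E^x[\Gamma_1] \leq 2\theta + 2 R r^\ell V(x)/\theta$. Using the gap after the block, and the bound $Q^{\ell + 2L} V \leq 2RV$, we then find that
\begin{align*}
\E^x\big[\Gamma_1 V(X_m)\big] &\leq R \, \E^x[\Gamma_1] + \frac{2 R r^\ell}{\theta} Q^{\ell + 2L} V(x)\\
&\leq 2 R \theta + \frac{6 R^2 r^\ell}{\theta} V(x) \leq \frac{1}{4} + \frac{1}{4} V(x) \leq \frac{1}{2} V(x).
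\end{align*}
By the Markov property and $V \geq 1$, the right-hand side of \eqref{eq: one copy} is at most $2^{-k} \mu_*(V) \leq R 2^{-k}$.
\end{proof}

\begin{corollary}\label{cor: initial laws}
Suppose that Assumption~\ref{ass: geometric} holds and that the filter forgets. There exist $C, c > 0$ such that the following hold for all initial laws with $\mu(V), \nu(V) < \infty$.
\begin{itemize}
\item[(i)] If $\mu \leq D \nu$ for a constant $D$, then $\E^\mu \|\pi^\mu_n - \pi^\nu_n\| \leq C D \nu(V) e^{-cn}$.
\item[(ii)] If the law of $(Y_n)_{n \geq 1}$ under $\P^\mu$ is absolutely continuous with respect to its law under $\P^\nu$, then $\P^\mu$-almost surely
\begin{equation}\label{eq: as rate}
\limsup_{n \to \infty} \frac{1}{n} \log \|\pi^\mu_n - \pi^\nu_n\| \leq -c.
\end{equation}
\end{itemize}
\end{corollary}

\begin{proof}
Let $k = \lceil n/2 \rceil$ and $\Delta^\mu_n = \|\pi^\mu_n - \Pi_k(Y_{(n-k,n]})\|$. By Lemma~\ref{lem: window} and Theorem~\ref{thm: rates}, we have $\E^\mu[\Delta^\mu_n] \leq C \mu(V) e^{-cn}$, and likewise for $\nu$. Also, $\|\pi^\mu_n - \pi^\nu_n\| \leq \Delta^\mu_n + \Delta^\nu_n$. Part (i) follows, since $\P^\mu \leq D \P^\nu$.

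By the Borel--Cantelli lemma, $\limsup_n \frac{1}{n} \log \Delta^\mu_n \leq -c$ holds $\P^\mu$-almost surely, and the corresponding bound for $\Delta^\nu_n$ holds $\P^\nu$-almost surely. The latter is an event of the observations, so it also holds $\P^\mu$-almost surely. This gives (ii).
\end{proof}

The exponent in part (i) of Theorem~\ref{thm: rates} cannot be improved, since $\beta = \beta_0$ when the observations are uninformative. The following example, in the spirit of \cite{Kaijser}, shows that two other features of our results are also necessary.

\begin{example}
Let $X_n = X_{n-1} + U_n$ modulo $2$, where the $U_n$ are independent fair bits. Let $Y_n$ be $U_n$, flipped independently with probability $\epsilon \in [0,\frac{1}{2}]$. Then $\beta_0(n) = 0$ for $n \geq 1$, while $\beta(n) = \frac{1}{2} (1 - 2\epsilon)^n$. The exponential rate of the filter thus cannot be bounded below in terms of the signal alone. For $\epsilon = 0$ the filter does not forget, although $\1_{\{X_0 = 0\}}$ is a cut of coverage $\frac{1}{2}$. The constant in part (iii) of Theorem~\ref{thm: criterion} is therefore sharp.
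\end{example}

\section{Stable filtering with jumps}\label{sec: filtering}

We now verify the criterion of Theorem~\ref{thm: criterion} for two classes of models. It is convenient to give the conclusion a name.

\begin{definition}\label{def: stable}
Under Assumption~\ref{ass: geometric}, we call the filter \emph{exponentially stable} if there are $C, c > 0$ such that $\beta(n) \leq C e^{-cn}$, the laws of $(Y_n)_{n \geq 1}$ under the measures $\P^\mu$ are all equivalent, and \eqref{eq: as rate} holds almost surely for all $\mu, \nu$ with $\mu(V), \nu(V) < \infty$.
\end{definition}

\subsection{Independent observation noise}

\begin{assumption}\label{ass: nondegenerate}
There are a probability measure $\varphi$ on $F$ and a measurable function $g > 0$ such that $P(x,\d x',\d y) = Q(x,\d x') \, g(x,x',y) \, \varphi(\d y)$.
\end{assumption}

This is the nondegeneracy condition of \cite{vH}, except that $g$ may also depend on $x$. It includes a Markov signal in continuous time, observed through $\d Y_t = h(X_t) \dd t + \d W_t$, where $W$ is independent of $X$ and $\int_0^1 |h(X_t)|^2 \dd t < \infty$ almost surely from every starting point. In that case the $n$-th observation is the increment path of $Y$ on $[n-1,n]$, and $\varphi$ is Wiener measure.

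\begin{theorem}\label{thm: independent}
Let Assumption~\ref{ass: nondegenerate} hold. If $\beta_0(n) \to 0$, then the filter forgets, and if $\beta_0(n) = O(n^{-q})$, then $\beta(n) = O(n^{-q})$. If the signal satisfies Assumption~\ref{ass: geometric}, then the filter is exponentially stable.
\end{theorem}

\begin{proof}
We apply Lemma~\ref{lem: bounded cut} to the model with the same signal and a constant observation, for which $\beta = \beta_0$. Writing $J$ for the law of $(X_0,X_{2L})$, we obtain a function $\rho^0 \colon E \times E \to [0,1]$ such that $\rho^0 \cdot J$ is a product measure of mass at least $1 - 8\beta_0(L)$.

In the original model, $(X_0,Y_{(0,2L]},X_{2L})$ has a strictly positive density $\bar{g}$ with respect to $J(\d x,\d x') \varphi^{\otimes 2L}(\d y)$. Let $\rho = \rho^0/\bar{g}$. Under $\rho \cdot \P$ these three variables are independent, so $\rho$ is a cut. Its coverage is at least $1 - 8\beta_0(L)$, which exceeds $\frac{1}{2}$ for large $L$.

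The claims now follow from Theorems~\ref{thm: criterion} and \ref{thm: rates} and Corollary~\ref{cor: initial laws}, once we know that the laws of the observations are equivalent. This is checked in Appendix~\ref{app: equivalence}.
\end{proof}

\subsection{A positivity condition for correlated noise}

With correlated noise, we replace Assumption~\ref{ass: nondegenerate} by the requirement that, whatever is observed, the signal can move anywhere. No upper bound is imposed, and the kernel may have a singular part.

\begin{assumption}\label{ass: positivity}
There are probability measures $\vartheta$ on $E$ and $\varphi$ on $F$ such that $\vartheta \otimes \varphi \ll P(x,\cdot)$ and $P(x,E \times \cdot) \ll \varphi$ for every $x \in E$.
\end{assumption}

\begin{proposition}\label{prop: positivity}
The conclusions of Theorem~\ref{thm: independent} also hold when Assumption~\ref{ass: nondegenerate} is replaced by Assumption~\ref{ass: positivity}.
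\end{proposition}

\begin{proof}
Choose $\vartheta \otimes \varphi$-null sets $Z_x \subset E \times F$, jointly measurable in $x$, such that $Z_x$ carries the part of $P(x,\cdot)$ which is singular to $\vartheta \otimes \varphi$. Then $e(x) := 1 - P(x,Z_x) > 0$. Call step $n$ \emph{regular} if $(X_n,Y_n) \notin Z_{X_{n-1}}$, and let $\tau$ be the first regular step.

Under $\P$, the sequence $e(X_n)$ is stationary and positive, so $\sum_n e(X_n) = \infty$ almost surely by Poincar\'e recurrence. By the conditional Borel--Cantelli lemma, $\P(\tau < \infty) = 1$. Considering the steps after time $n$, we also get $\P^\mu(\tau = \infty) \leq \|\mu Q^n - \mu_*\|$ for every $n$. Under Assumption~\ref{ass: geometric}, $\tau$ is thus finite almost surely for every initial law.

For $j \geq 1$, let $\Xi_j$ be the law of $\mathcal{Z}_j := (Y_{(0,\infty)},X_{[j,\infty)})$ obtained by sampling $(X_j,Y_{(0,j]})$ from $\vartheta \otimes \varphi^{\otimes j}$, and then running the chain. We claim that, for every $x$,
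\begin{equation}\label{eq: sandwich}
\P^x(\mathcal{Z}_j \in \cdot \, , \ \tau = j) \ll \Xi_j \ll \P^x(\mathcal{Z}_j \in \cdot \,).
\end{equation}
By the Markov property it suffices to check this for $(X_j,Y_{(0,j]})$. Assumption~\ref{ass: positivity} and induction show that the law of $Y_{(0,j-1]}$ is equivalent to $\varphi^{\otimes (j-1)}$. Given the past, the law of $(X_j,Y_j)$ dominates $\vartheta \otimes \varphi$, and its restriction to regular steps is dominated by $\vartheta \otimes \varphi$. This proves the claim.

Let $\Xi^L$ be the distribution of $(Y_{(0,L]},X_L)$ under $\sum_{j \leq L} \Xi_j$. By the second relation in \eqref{eq: sandwich}, the measure $\mu_* \otimes \Xi^L$ has a density $\rho$ with respect to the law of $(X_0,Y_{(0,L]},X_L)$. Under this measure $X_0$ is independent of the other two variables, so $\rho$ is a cut. The set $\{\rho = 0\}$ is null for $\mu_* \otimes \Xi^L$, so the first relation in \eqref{eq: sandwich} gives $\P(\rho = 0, \tau \leq L) = 0$. The coverage is therefore at least $\P(\tau \leq L)$, which tends to one, and Theorems~\ref{thm: criterion} and \ref{thm: rates} apply.

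Finally, let Assumption~\ref{ass: geometric} hold. By \eqref{eq: sandwich}, an event of the observations which is $\P^\nu$-null is null for every $\Xi_j$. It is then $\P^\mu$-null, because $\tau < \infty$. The laws of the observations are thus equivalent, and Corollary~\ref{cor: initial laws} applies.
\end{proof}

\subsection{Reformulation as a rough differential equation}

We return to the model \eqref{eq: model}, with a signal in $\R^d$ and standard Borel mark spaces $\U_1, \U_2$.

\begin{assumption}\label{ass: coefficients}
The coefficients $b, \sigma_1, f_1, f_2$ are $C^3$, the coefficient $\sigma_0$ is $C^\infty$, and all of these have bounded first derivatives. The measures $\nu_i$ are $\sigma$-finite, and the vector-valued functions $g_i$ belong to $L^2(\nu_i)$. The function $h$ is bounded and measurable. The function $\lambda$ is measurable and strictly positive, with $\sup_x \int_{\U_2} (\lambda(x,u) - 1)^2 \, \nu_2(\d u) < \infty$.
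\end{assumption}

\begin{assumption}\label{ass: brackets}
The columns $\sigma_0^1, \sigma_0^2, \ldots$ of $\sigma_0$, together with their iterated Lie brackets, span $\R^d$ at every point.
\end{assumption}

As in \cite{APT}, we work under a reference measure $\tP^x$, for which $X_0 = x$, the processes $B$ and $Y$ are Brownian motions, $N_i$ is Poisson with intensity $\nu_i(\d u) \dd t$, and all four are independent. The signal is then the strong solution of
\begin{equation}\label{eq: Levy SDE}
\d X_t = \sV(X_{t-}) \dd G_t, \qquad G_t = \bigg(t, B_t, Y_t, \int_0^t \int_{\U_1} g_1 \dd \tN_1, \int_0^t \int_{\U_2} g_2 \dd \tN_2\bigg),
\end{equation}
where $\sV = (b,\sigma_0,\sigma_1,f_1,f_2)$. The physical measure has density $\Lambda_t$ with respect to $\tP^x$ up to time $t$, where $\Lambda$ is the stochastic exponential of
\[ \int_0^\cdot h(X_s)^\top \dd Y_s + \int_0^\cdot \int_{\U_2} \big(\lambda(X_{s-},u) - 1\big) \, \tN_2(\d s,\d u). \]
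This martingale has bounded predictable quadratic variation on compact intervals, and its jumps exceed $-1$. Hence $\Lambda$ is a strictly positive martingale.

Let $O_n$ consist of the increments of $Y$ and $N_2$ on $(n-1,n]$. Under the physical measure, $(X_n,O_n)$ is a hidden Markov model in the sense of Section~\ref{sec: prelim}, with $O_n$ as the $n$-th observation. Its kernel $P(x,\cdot)$ is the law of $(X_1,O_1)$ under $\Lambda_1 \cdot \tP^x$. We let $\varphi$ be the law of $O_1$ under $\tP^x$, which does not depend on $x$.

\begin{proposition}\label{prop: rough positivity}
Under Assumptions~\ref{ass: coefficients} and \ref{ass: brackets}, the model satisfies Assumption~\ref{ass: positivity}, where $\vartheta$ is any probability measure equivalent to Lebesgue measure.
\end{proposition}

\begin{proof}
Since $\Lambda_1 > 0$, we may work under $\tP^x$, and the condition on the law of $O_1$ is immediate. Let $A$ be a measurable set with $\tP^x((X_1,O_1) \in A) = 0$, and write $A_o = \{z \in \R^d : (z,o) \in A\}$. We must show that $A_{O_1}$ is almost surely Lebesgue null.

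\emph{Controls:}
For a word $w = (i_1, \ldots, i_m)$ and $a \in \R^m$, let
\[ \Phi_w(x',a) = \exp(a_m \sigma_0^{i_m}) \circ \cdots \circ \exp(a_1 \sigma_0^{i_1})(x'). \]
These flows are global diffeomorphisms, since $\sigma_0$ is Lipschitz. We use two classical consequences of Assumption~\ref{ass: brackets}; see \cite[Chs.~2--3]{Jurdjevic}. For each $x'$, some map $\Phi_w(x',\cdot)$ has rank $d$ at some point (Krener's theorem), and any two points are joined by a composition of the flows (Chow's theorem). Concatenating the two words, we see that for all $x', z \in \R^d$ there are $w$ and $a^*$ such that
\begin{equation}\label{eq: normal}
\Phi_w(x',a^*) = z, \qquad \operatorname{rank} \partial_a \Phi_w(x',a^*) = d.
\end{equation}

For $\epsilon \in \{1, \frac{1}{2}, \frac{1}{3}, \ldots\}$, we split $[1-\epsilon,1]$ into $m$ equal parts. Let $H^a$ be the piecewise linear path which vanishes up to time $1 - \epsilon$, and which moves by $a_l$ in the direction of $B^{i_l}$ during the $l$-th part. The total variation of $H^a - H^{\tilde{a}}$ is $\sum_l |a_l - \tilde{a}_l|$, whatever the value of $\epsilon$. The ODE $\d \xi = \sV(\xi) \dd H^a$ carries $x'$ to $\Phi_w(x',a)$.

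\emph{Freezing the noise:}
Let $X^a$ solve \eqref{eq: Levy SDE} with $G + H^a$ in place of $G$. The shift affects only $B$. By the Cameron--Martin theorem, for each $a$ we therefore have $X^a_1 \notin A_{O_1}$ almost surely.

Let $\bG$ be the It\^o lift of $G$. For each integer $K$, choose $\sV_K \in C^3_b$ which agrees with $\sV$ on the ball of radius $K$. Let $\xi^a$ be the solution of the RDE
\[ \d \xi^a = \sV_K(\xi^a_-) \dd (T_{H^a} \bG) \quad \text{on } [1-\epsilon,1], \qquad \xi^a_{1-\epsilon} = X_{1-\epsilon}. \]
By Theorem~\ref{thm: RDE}(i) and Lemma~\ref{lem: translation}, for almost every $\omega$ the solution $\xi^a(\omega)$ is defined for all $a$, and is locally Lipschitz in $a$. For fixed $a$, Theorem~\ref{thm: RDE}(ii) and pathwise uniqueness show that $\xi^a = X^a$ almost surely on $\{\sup_t |\xi^a_t| < K\}$.

There are only countably many triples $(w,\epsilon,K)$. By Fubini's theorem, almost every $\omega$ thus has the following property: for every such triple,
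\begin{equation}\label{eq: avoid}
\xi^a_1(\omega) \notin A_{O_1(\omega)} \quad \text{for Lebesgue almost every } a \text{ with } \sup_t |\xi^a_t(\omega)| < K.
\end{equation}
We fix such an $\omega$, for which in addition $\bG(\omega)$ and $X(\omega)$ do not jump at time $1$. The rest of the argument is deterministic.

\emph{Steering:}
Let $z \in \R^d$, and choose $w$ and $a^*$ as in \eqref{eq: normal}, with $x' = X_1(\omega)$. Choose $K$ so large that the ODE trajectories from $x'$ with $|a - a^*| \leq 1$ remain in the ball of radius $K - 1$. As $\epsilon \to 0$, we have $X_{1-\epsilon} \to x'$, and $\|\bG\|_{p,[1-\epsilon,1]} \to 0$ by Theorem~\ref{thm: RDE}(iii). By Lemma~\ref{lem: translation}, $\|T_{H^a} \bG - T_{H^a} 0\|_{p,[1-\epsilon,1]} \to 0$ uniformly in $|a - a^*| \leq 1$. It then follows from Theorem~\ref{thm: RDE}(i) that, for these $a$, the path $\xi^a$ stays in the open ball of radius $K$ once $\epsilon$ is small, and that
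\begin{equation}\label{eq: steering}
\sup_{|a - a^*| \leq 1} |\xi^a_1 - \Phi_w(x',a)| \to 0 \qquad \text{as} \quad \epsilon \to 0.
\end{equation}

By \eqref{eq: normal}, there is a closed $d$-dimensional disc $\mathcal{D}$, centred at $a^*$ and of radius at most $\frac{1}{2}$, which $\Phi_w(x',\cdot)$ maps diffeomorphically onto a neighbourhood of $z$. Choose $\delta > 0$ such that $|\Phi_w(x',\cdot) - z| \geq 2\delta$ on $\partial \mathcal{D}$. By homotopy invariance of the Brouwer degree, the image of any continuous map on $\mathcal{D}$ which is uniformly within $\delta$ of $\Phi_w(x',\cdot)$ contains the open ball $\mathcal{B}$ of radius $\delta$ about $z$.

Fix $\epsilon$ so small that the supremum in \eqref{eq: steering} is less than $\delta/2$. Then $a \mapsto \xi^a_1$ maps every sufficiently small translate of $\mathcal{D}$ onto a set containing $\mathcal{B}$. By \eqref{eq: avoid} and Fubini's theorem, we may choose the translate so that $\xi^a_1 \notin A_{O_1}$ for almost every $a$ in it, with respect to $d$-dimensional Lebesgue measure. Since Lipschitz maps between $d$-dimensional spaces preserve null sets, $\mathcal{B} \cap A_{O_1}$ is null. As $z$ was arbitrary, $A_{O_1}$ is null.
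\end{proof}

\subsection{Stability}

Combining Propositions~\ref{prop: positivity} and \ref{prop: rough positivity}, we obtain our main result for correlated noise.

\begin{theorem}\label{thm: correlated}
Let the model \eqref{eq: model} satisfy Assumptions~\ref{ass: coefficients} and \ref{ass: brackets}. Suppose that, under the physical measure, the signal has an invariant law, and consider the filter at integer times. If $\beta_0(n) \to 0$, then the filter forgets, and if $\beta_0(n) = O(n^{-q})$, then $\beta(n) = O(n^{-q})$. If the signal satisfies Assumption~\ref{ass: geometric}, then the filter is exponentially stable.
\end{theorem}

\begin{remark}
In this setting, Assumption~\ref{ass: geometric} reduces to a Lyapunov condition. Suppose that $Q$ is Feller, and that $QV \leq aV + C$ for some $a < 1$ and some $V \geq 1$ with compact sublevel sets. By Proposition~\ref{prop: rough positivity}, every $Q(x,\cdot)$ dominates Lebesgue measure, so the signal is irreducible and aperiodic. Compact sets are then petite by \cite[Proposition~6.2.8]{MT}, and Assumption~\ref{ass: geometric} follows from \cite[Theorem~16.0.1]{MT}.
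\end{remark}

\begin{example}
Some condition on the unobserved noise is needed. Let $\d X_t = -X_t \dd t + \d Y_t$, with $h = 0$ and no jumps. The signal is a geometrically ergodic Ornstein--Uhlenbeck process, and Assumption~\ref{ass: coefficients} holds. However, the filter which is told $X_0$ is a Dirac mass, while the stationary filter is a nondegenerate Gaussian law. Hence $\beta(n) = 1$ for every $n$.
\end{example}

We do not claim that Assumption~\ref{ass: brackets} is necessary. The exact condition is that of Theorem~\ref{thm: criterion}, and we leave open its description in terms of the vector fields when brackets with $b$ or $\sigma_1$ are required.

\begin{remark}
Theorem~\ref{thm: correlated} extends robust filtering to an infinite horizon. Suppose that Assumption~\ref{ass: geometric} holds, and that the model, started from $\mu_*$, also meets the hypotheses of \cite[Section~5]{APT}. For $f \in C^1_b$, it is shown there that $\Pi_k(\cdot)(f)$ has a version $\Theta^f_k$ which is a locally Lipschitz function of the lifted observation noise on $[0,k]$. Writing $\mathbf{O}_{[n-k,n]}$ for this lift over the most recent window, Lemma~\ref{lem: window} gives
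\begin{equation*}
\sup_{n \geq 2k} \E^\mu \big| \pi^\mu_n(f) - \Theta^f_k(\mathbf{O}_{[n-k,n]}) \big| \leq C \mu(V) \|f\|_\infty e^{-ck}.
\end{equation*}
A single continuous function of a rough path, on a window of length $O(\log(1/\epsilon))$, thus approximates the filter to accuracy $\epsilon$ at all later integer times.
\end{remark}

\appendix

\section{Auxiliary results}

\subsection{Proof of Lemma~\ref{lem: translation}}\label{app: translation}

The estimate for the first level is immediate. The three additional terms in the second level are bilinear. Each of them is bounded on $[u,v]$ by $2 \|\zeta\|_{p,[u,v]} \|H\|_{1\textup{-var},[u,v]}$, where $\zeta$ is $\eta$ or $H$; for the integral against $\eta$, this follows after integrating by parts. For any partition, the Cauchy--Schwarz inequality and superadditivity give
\[ \sum_{[u,v]} \big( \|\zeta\|_{p,[u,v]} \|H\|_{1\textup{-var},[u,v]} \big)^{\frac{p}{2}} \leq \big( \|\zeta\|_p \|H\|_{1\textup{-var}} \big)^{\frac{p}{2}}. \]
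The bilinear maps are therefore bounded into the space of two-parameter functions of finite $\frac{p}{2}$-variation, and hence are Lipschitz on bounded sets. \qed

\subsection{Equivalence of the observation laws}\label{app: equivalence}

The following argument completes the proof of Theorem~\ref{thm: independent}; similar statements appear in \cite{vH}. Let Assumptions~\ref{ass: geometric} and \ref{ass: nondegenerate} hold. Given the signal, the observations are independent, with positive densities. For every $m$ and every initial law, the conditional law of $Y_{(0,m]}$ given $Y_{(m,\infty)}$ is thus equivalent to $\varphi^{\otimes m}$.

Suppose that $\P^\nu(Y_{(0,\infty)} \in A) = 0$. Let $A_m$ be the set of sequences $y$ for which the section $\{y' \in F^m : (y',y) \in A\}$ has positive $\varphi^{\otimes m}$-measure. Then $\P^\nu(Y_{(m,\infty)} \in A_m) = 0$, and hence
\[ \P^\mu(Y_{(0,\infty)} \in A) \leq \P^\mu(Y_{(m,\infty)} \in A_m) \leq \|\mu Q^m - \nu Q^m\|. \]
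By Assumption~\ref{ass: geometric} and dominated convergence, the right-hand side tends to zero as $m \to \infty$. \qed

\begin{thebibliography}{99}
\small

\bibitem{AKS} S.~Aida, S.~Kusuoka and D.~Stroock. On the support of Wiener functionals. In \emph{Asymptotic Problems in Probability Theory: Wiener Functionals and Asymptotics}, Longman, 1993.

\bibitem{APT} A.~L.~Allan, J.~Pieper and J.~Teichmann. Rough SDEs and robust filtering for jump-diffusions. Preprint arXiv:2507.05930, 2025.

\bibitem{AZ} R.~Atar and O.~Zeitouni. Exponential stability for nonlinear filtering. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 33:697--725, 1997.

\bibitem{BCL} P.~Baxendale, P.~Chigansky and R.~Liptser. Asymptotic stability of the Wonham filter: ergodic and nonergodic signals. \emph{SIAM J. Control Optim.}, 43:643--669, 2004.

\bibitem{vdB} J.~van den Berg. A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet. \emph{Comm. Math. Phys.}, 152:161--166, 1993.

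\bibitem{Blackwell} D.~Blackwell. The entropy of functions of finite-state Markov chains. In \emph{Transactions of the First Prague Conference on Information Theory}, 13--20, 1957.

\bibitem{CF} I.~Chevyrev and P.~K.~Friz. Canonical RDEs and general semimartingales as rough paths. \emph{Ann. Probab.}, 47:420--463, 2019.

\bibitem{CL} P.~Chigansky and R.~Liptser. Stability of nonlinear filters in nonmixing case. \emph{Ann. Appl. Probab.}, 14:2038--2056, 2004.

\bibitem{CDFO} D.~Crisan, J.~Diehl, P.~K.~Friz and H.~Oberhauser. Robust filtering: correlated noise and multidimensional observation. \emph{Ann. Appl. Probab.}, 23:2139--2160, 2013.

\bibitem{DMG} P.~Del Moral and A.~Guionnet. On the stability of interacting processes with applications to filtering and genetic algorithms. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 37:155--194, 2001.

\bibitem{DFMP} R.~Douc, G.~Fort, E.~Moulines and P.~Priouret. Forgetting the initial distribution for hidden Markov models. \emph{Stochastic Process. Appl.}, 119:1235--1256, 2009.

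\bibitem{FZ} P.~K.~Friz and H.~Zhang. Differential equations driven by rough paths with jumps. \emph{J. Differential Equations}, 264:6226--6301, 2018.

\bibitem{GT} G.~Giacomin and F.~L.~Toninelli. The localized phase of disordered copolymers with adsorption. \emph{ALEA}, 1:149--180, 2006.

\bibitem{vH} R.~van Handel. The stability of conditional Markov processes and Markov chains in random environments. \emph{Ann. Probab.}, 37:1876--1925, 2009.

\bibitem{Jurdjevic} V.~Jurdjevic. \emph{Geometric Control Theory}. Cambridge University Press, 1997.

\bibitem{Kaijser} T.~Kaijser. A limit theorem for partially observed Markov chains. \emph{Ann. Probab.}, 3:677--696, 1975.

\bibitem{KV} M.~L.~Kleptsyna and A.~Yu.~Veretennikov. On discrete time ergodic filters with wrong initial data. \emph{Probab. Theory Related Fields}, 141:411--444, 2008.

\bibitem{Kunita} H.~Kunita. Asymptotic behavior of the nonlinear filtering errors of Markov processes. \emph{J. Multivariate Anal.}, 1:365--393, 1971.

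\bibitem{LS} J.~Lember and J.~Sova. Exponential forgetting of smoothing distributions for pairwise Markov models. \emph{Electron. J. Probab.}, 26, 2021.

\bibitem{MY} C.~McDonald and S.~Y\"uksel. Exponential filter stability via Dobrushin's coefficient. \emph{Electron. Commun. Probab.}, 25, 2020.

\bibitem{Mehta} P.~G.~Mehta. Duality theory for filter stability in hidden Markov models. Preprint arXiv:2610.15085, 2026.

\bibitem{MT} S.~Meyn and R.~L.~Tweedie. \emph{Markov Chains and Stochastic Stability}. Cambridge University Press, 2nd edition, 2009.

\bibitem{Nishimori} H.~Nishimori. \emph{Statistical Physics of Spin Glasses and Information Processing}. Oxford University Press, 2001.

\bibitem{Nummelin} E.~Nummelin. A splitting technique for Harris recurrent Markov chains. \emph{Z. Wahrsch. Verw. Gebiete}, 43:309--318, 1978.

\bibitem{TvH1} X.~T.~Tong and R.~van Handel. Ergodicity and stability of the conditional distributions of nondegenerate Markov chains. \emph{Ann. Appl. Probab.}, 22:1495--1540, 2012.

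\bibitem{TvH2} X.~T.~Tong and R.~van Handel. Conditional ergodicity in infinite dimension. \emph{Ann. Probab.}, 42:2243--2313, 2014.

\end{thebibliography}

\end{document}
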